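\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textit{\roman{enumi})}}
\newcommand{\Rl}{\mathbb R}
\newcommand{\Cl}{\mathbb C}
\newcommand{\Nl}{\mathbb N}
\newcommand{\Zl}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Tu}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\Hil}{\mathscr H}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{{\boldsymbol a}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

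\title{A Logarithmic Area Law for the Modular Nuclearity Index\\ of Integrable Quantum Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the nuclear norm of the modular map of two wedges at distance $s$, in two-dimensional quantum field theories with a factorizing S-matrix and mass gap $m$. For a class of S-matrices that includes the repulsive sine-Gordon model, this norm and all $p$-nuclear quasi-norms lie between two positive powers of $1/ms$ as $s\to0$. Their logarithm therefore has the exact order $\ell=\log(1/ms)$. The lower bound holds for every S-matrix.

For the sinh-Gordon model the same law is proved up to a factor $\log^2\ell$, and for the $O(N)$ $\sigma$-models we obtain the upper bound $\ell^2\log\ell$. At large distances the method gives $p$-nuclearity for all regular S-matrices, without the intertwiner property and the condition on $S(0)$ assumed by Alazzawi and Lechner.
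\end{abstract}

\section{Introduction and Overview}

This paper belongs to the operator-algebraic approach to integrable quantum field theories, which starts from a two-particle S-matrix $S$ rather than from a Lagrangian \cite{Sch,L08,LS,AL}. The S-matrix determines a von Neumann algebra $\M$ for the right wedge, a vacuum vector $\Omega$, and a modular operator $\Delta$. With $U_s$ the spatial translation by $s>0$, the central object is the map
\begin{equation}\label{Xi}
\Xi(s):\M\to\Hil,\qquad \Xi(s)A=\Delta^{1/4}U_sA\Omega .
\end{equation}
If it is nuclear \cite{BDL}, then double cones of diameter larger than $s$ contain enough observables to solve the inverse scattering problem \cite{BL,L08,LS}.

Nuclearity at all distances is known for the constant scattering functions $\pm1$ \cite{BL,L05}. For general particle spectra, the main theorem of Alazzawi and Lechner \cite[Thm.~5.3]{AL} states that $\Xi(s)$ is nuclear for $s$ above some $s_{\min}$, provided that $S$ is regular, has an ``intertwiner property'', and equals minus the flip at rapidity zero. This includes the scalar result of \cite{L08} in corrected form.

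The size of the nuclear norm matters as well. Hollands and Sanders showed that $\log\|\Xi(s)\|_1$ dominates the relative entanglement entropy of the two wedges \cite{HS}; see \cite{PW} for the role of $p$-nuclearity. Their estimates for integrable models concern large distances, while for free Dirac fields they also found short-distance bounds. Replica computations predict an entanglement of order $\log(1/ms)$ in two dimensions \cite{CCD}. The natural quantitative form of the nuclearity theorem is thus a {\em power law} for $\|\Xi(s)\|_1$ as $s\to0$. We know of no published short-distance estimate of this norm for a non-constant S-matrix.

\medskip

Our results are stated in terms of $\ell=3+\log^+(1/ms)$ and a {\em winding matrix} $w$, which is read off from the growth of $S$ just below the real line (Def.~\ref{def:w}). For S-matrices obeying an exclusion rule at equal rapidities, and every $0<p\le1$, Thm.~\ref{thm:upper} gives the following bounds at all distances.
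\begin{center}
\begin{tabular}{l|l|l}
Hypothesis & Example & $\log\|\Xi(s)\|_p\le$\\\hline
$\|w\|<1$ & repulsive sine-Gordon & $C\ell$\\
$\|w\|\le1$, $S$ diagonal & sinh-Gordon & $C\ell\log^2\ell$\\
order $1$ (Def.~\ref{def:order}) & $O(N)$ $\sigma$-models & $C\ell^2\log\ell$\\
$\|w\|\le1$ & & $C\ell^3\log\ell$
\end{tabular}
\end{center}
Thm.~\ref{thm:lower} shows that $\log\|\Xi(s)\|_1\ge c\ell-C$ for every S-matrix. The first line is therefore optimal, and the second is optimal up to the factor $\log^2\ell$. Thm.~\ref{thm:upper} also contains \cite[Thm.~5.3]{AL}, with regularity as the only hypothesis. We have not been able to prove the power law itself when $\|w\|=1$.

\medskip

As in \cite{L08,AL}, the proof uses analytic continuation of the wavefunctions $(A\Omega)_n$. The difficulty is that about $\ell$ particles or more contribute, so that an estimate losing a factor $n^n$ cannot give the right order. After fixing the setting in Section~\ref{sec:setting}, we proceed in three steps.

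In Section~\ref{sec:hardy} we show that contracting $(A\Omega)_n$ with a vector in some of its variables gives again the wavefunction of an element of $\M$, at a cost of only $\sqrt{n+1}$ in norm. The argument doubles the one-particle space, as in the second quantization of contractions \cite{BKS}. It bounds Hardy norms on tubes of fixed width by the {\em fourth root} of the nuclear norm to be estimated, which allows an induction on $n$.

In Section~\ref{sec:coulomb}, Jensen's formula turns the zeros of the wavefunctions at equal rapidities into a Coulomb gas weight that limits the particle number. A weight of this kind, computed from explicit form factors, underlies Kozlowski's convergence proof for the sinh-Gordon model \cite{K}.

In Section~\ref{sec:sampling} we show that a wavefunction is small if it vanishes at the solutions of certain scalar Bethe equations, and we count these solutions. The ingredients are the convexity argument of Yang and Yang \cite{YY}, contour shifts like those used for finite-size corrections \cite{Lu}, and Smolyak's sparse quadrature \cite{Sm}. The main theorems and the examples follow in Section~\ref{sec:main}.

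\section{Factorizing S-matrices and the modular map}\label{sec:setting}

\subsection{Wedge algebras and nuclear maps}

We work in the framework of \cite{LS,AL}. The one-particle space is $L^2(\Rl,d\te)\otimes\K$ with $d=\dim\K<\infty$, and $m>0$ is the smallest mass. An S-matrix is a bounded continuous function $S$ from $\{0\le\im\zeta\le\pi\}$ to $\mathcal B(\K\otimes\K)$, analytic in the interior. It satisfies $S(\te)^*=S(\te)^{-1}=S(-\te)$, the Yang--Baxter equation in braid form, the crossing relation
\begin{equation}\label{crossing}
(\Gamma u_1\otimes u_2,S(i\pi-\te)\,v_1\otimes\Gamma v_2)=(u_2\otimes v_2,S(\te)\,u_1\otimes v_1)
\end{equation}
with $\Gamma$ the charge conjugation, and PCT, translation and gauge invariance \cite[Def.~2.1]{AL}. It is {\em regular} if it extends to a bounded analytic function on $-\kappa\le\im\zeta\le\pi+\kappa$ for some $0<\kappa<\pi/2$.

The space $\Hil_n\subset L^2(\Rl^n,\K^{\otimes n})$ consists of the solutions of
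\begin{equation}\label{sym}
\psi(\te)=S(\te_{k+1}-\te_k)_{k,k+1}\,\psi(\te_1,\dots,\te_{k+1},\te_k,\dots,\te_n),\qquad 1\le k<n.
\end{equation}
The right hand sides generate a unitary representation $D_n$ of $\mathfrak S_n$, whose mean $P_n$ projects onto $\Hil_n$. On $\Hil=\bigoplus_n\Hil_n$ we have creation operators $z^\dagger(g)\Psi_n=\sqrt{n+1}P_{n+1}(g\otimes\Psi_n)$ and their adjoints $z(g)$. For a real test function $f=f^*$ with mass shell restriction $f^+$, put $\phi(f)=z^\dagger(f^+)+z(f^+)$. The field $\phi'(f)$ is defined in the same way, with particles created and annihilated in the last variable.

We use the following facts \cite[Thm.~2.5, Props.~3.1, 3.3]{AL}. Finite particle vectors are entire analytic for both fields. The $\phi'(f)$ with $f$ supported in the right wedge generate $\M$, the $\phi(f)$ with $f$ supported in the left wedge generate $\M'$, and $\Omega$ is cyclic and separating for $\M$. One has $U_s\M U_s^*\subset\M$, and $\Delta^{y/2\pi}$ continues all rapidities to $\te_j-iy$. With $H$ and $P$ the energy and momentum, it follows that
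\begin{equation}\label{shift}
\Delta^{y/2\pi}U_sA\Omega=e^{-is\cos y\,P}e^{-s\sin y\,H}\Delta^{y/2\pi}A\Omega,\qquad A\in\M,\quad 0\le y\le\pi .
\end{equation}
In particular $\Xi(s)A=e^{-sH}\Delta^{1/4}A\Omega$. We write $\Xi_n(s)$ for the $n$-particle part. For $y\in\Rl^n$ we put $\psi_y=e^{-iy\cdot\nabla}\psi=\psi(\,\cdot-iy)$, defined by the spectral theorem. By H\"older's inequality, $\log\|\psi_y\|_2$ is convex in $y$.

Constants $c,C>0$ may depend on the model and on $p$, but never on $s$ or $n$. Further dependences are shown as subscripts.

For a map $T$ from a Banach space $\X$ to a Hilbert space and $0<p\le1$, let $\|T\|_p^p$ be the infimum of $\sum_k\|\varphi_k\|^p\|y_k\|^p$ over all representations $T=\sum_k\varphi_k(\cdot)y_k$. Then $\|T\|\le\|T\|_1\le\|T\|_p$.

\begin{lemma}\label{lem:nuc}
\begin{enumerate}
\item If $\sum_i|\varphi(x_i)|^2\le\|\varphi\|^2$ for all $\varphi\in\X^*$, then $\sum_i\|Tx_i\|^2\le\|T\|_1^2$. If $(e_i)$ is orthonormal, then $\sum_i\|T^*e_i\|^2\le\|T\|_1^2$.
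\item Let $B\ge\|T\|$ and $D\ge0$. Suppose that for each integer $t\ge1$ there is a closed subspace $\X_t$ of codimension at most $k_t=e^{D+pt/8}$ with $\|T|_{\X_t}\|\le Be^{-t}$. Then $\|T\|_p\le C_pBe^{2D/p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $i)$ is Minkowski's inequality applied to a representation of $T$. For $ii)$, Auerbach's lemma gives projections $\Pi_t$ onto $\X_t$ with $\|\Pi_t\|\le3k_t$. Put $T_t=T(1-\Pi_t)$ and $T_0=0$. Then $T_t\to T$, and $T_t-T_{t-1}$ has rank at most $2k_t$ and norm at most $12k_tBe^{-t}$. By Auerbach's lemma again, $\|T\|_p^p\le\sum_t2k_t(12k_tBe^{-t})^p\le C_pB^pe^{2D}$.
\end{proof}

\subsection{The winding matrix}

Let $S$ be regular. A {\em block decomposition} is an orthogonal decomposition $\K=\bigoplus_a\K_a$ such that $S(\te)$ maps $\K_b\otimes\K_a$ to $\K_a\otimes\K_b$. A single block is always allowed. The decomposition is {\em exclusive} if $S(0)=-1$ on each $\K_a\otimes\K_a$.

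For a sequence $\ba=(a_1,\dots,a_n)$ of block labels, $\psi^\ba$ denotes the corresponding component of $\psi$. By \eqref{sym}, $\|\psi^\ba(\te)\|$ is invariant under permutations of the pairs $(a_j,\te_j)$ for real $\te$. In the exclusive case, a continuous solution of \eqref{sym} satisfies
\begin{equation}\label{pauli}
\psi^\ba(\te)=0\quad\text{if $(a_i,\te_i)=(a_j,\te_j)$ for some $i\ne j$.}
\end{equation}

\begin{definition}\label{def:w}
For $0<\la\le\kappa$ let $u_{ab}(\te)=\log^+\|S(\te-i\la)|_{\K_b\otimes\K_a}\|$. The winding matrix is $w_{ab}=(2\pi\la)^{-1}\int u_{ab}\in[0,\infty]$. If it is finite, we put $\hat w_{ab}(k)=(2\pi\la)^{-1}\int u_{ab}(\te)e^{-ik\te}d\te$.
\end{definition}

Since $S(\zeta)^*=S(-\bar\zeta)$, we have $u_{ab}(\te)=u_{ba}(-\te)$. Thus $w$ is symmetric, $\hat w(k)$ is hermitian, and $\|\hat w(k)\|\le\|w\|$.

\begin{lemma}\label{lem:phase}
There are analytic functions $\eta_{ab}$ on $|\im\zeta|<\la$, real on $\Rl$ and with bounded imaginary part, such that $\eta_{ab}(0)=0$, $\eta_{ba}(\zeta)=-\eta_{ab}(-\zeta)$, and
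\begin{gather}
\log^+\|S(\te-iy)|_{\K_b\otimes\K_a}\|\le\im\eta_{ab}(\te+iy),\qquad 0\le y<\la,\label{major}\\
0\le\eta_{ab}'\le C\ \text{ on }\Rl,\qquad \int_\Rl\eta'_{ab}=2\pi w_{ab}.\label{eta}
\end{gather}
The entries of $w$ do not increase when $\la$ is decreased.
\end{lemma}
\begin{proof}
Let $h_{ab}$ be the bounded harmonic function on $0<\im\zeta<\la$ with boundary values $0$ below and $u_{ab}$ above. It dominates the left hand side of \eqref{major}, which is bounded and subharmonic. Extend $h_{ab}$ by odd reflection, and define $\eta_{ab}$ by $\im\eta_{ab}=h_{ab}$ and $\eta_{ab}(0)=0$. The symmetry follows from that of $u$. By Poisson's formula, $\eta'_{ab}$ is on $\Rl$ the convolution of $u_{ab}$ with $\frac{\pi}{4\la^2}\cosh^{-2}\frac{\pi\te}{2\la}$, which gives \eqref{eta}. The last claim follows from $\int h_{ab}(\te+iy)d\te=2\pi y\,w_{ab}$.
\end{proof}

From now on we take $\la\le\min\{\kappa/4,\pi/32\}$.

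\begin{definition}\label{def:order}
A regular S-matrix has order $\alpha\in\{0,1,2\}$ if, for some exclusive block decomposition and some such $\la$, we have $\|w\|\le1$ and
\begin{equation}\label{order}
\frac{\sinh\la k}{\la k}-\hat w(k)\ge c|k|^\alpha,\qquad |k|\le1 .
\end{equation}
\end{definition}

For an exclusive decomposition, $\|w\|<1$ implies order $0$, and $\|w\|\le1$ implies order $2$. We write
\[
\ell=3+\log^+\frac1{ms},\qquad \LL_0=\ell,\qquad \LL_1=\ell^2\log\ell,\qquad \LL_2=\ell^3\log\ell .
\]

\section{Hardy bounds from nuclear norms}\label{sec:hardy}

For $0<j<n$ we view $\Hil_n$ as a subspace of $\Hil_j\otimes\Hil_{n-j}$. For $\xi\in\Hil_{n-j}$, we write $1\otimes\xi^*$ for the contraction with $\xi$ in the second factor.

\begin{lemma}\label{lem:slice}
Let $A\in\M$ and $0<j<n$. There is an antilinear map $\Hil_{n-j}\ni\xi\mapsto B_\xi\in\M$ with
\[
(B_\xi\Omega)_j=(1\otimes\xi^*)(A\Omega)_n,\qquad \|B_\xi\|\le\sqrt{n+1}\,\|A\|\,\|\xi\| .
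\]
\end{lemma}
\begin{proof}
The tensor product of $S$ with the flip of $\Cl^2\otimes\Cl^2$ is an S-matrix on $\K\otimes\Cl^2$, with the gauge group enlarged by $O(2)$. We mark the objects of this model by a tilde, and call the basis vectors $\mathsf e_1,\mathsf e_2$ of $\Cl^2$ colours.

Consider a vector with $i$ particles of the first colour and $r$ of the second. By \eqref{sym} it is determined by the component in which the first colour comes first, and this component is an arbitrary element of $\Hil_i\otimes\Hil_r$. Multiplying it by $\binom{i+r}{i}^{1/2}$ defines a unitary $V:\tilde\Hil\to\Hil\otimes\Hil$. The identity $(i+r)\binom{i+r-1}{i-1}=i\binom{i+r}{i}$ gives $V\tilde z(g\otimes\mathsf e_1)V^*=z(g)\otimes1$. Hence $V\tilde\M'V^*\supset\M'\otimes1$.

Put $q=j/n$ and $\mathsf e=\sqrt q\,\mathsf e_1+\sqrt{1-q}\,\mathsf e_2$. The vectors $\bigoplus_r\Psi_r\otimes\mathsf e^{\otimes r}$ form a copy of $\Hil$ in $\tilde\Hil$, on which $\tilde\phi'(f\otimes\mathsf e)$ acts as $\phi'(f)$. Restriction to this subspace is a normal homomorphism onto $\M$ from the subalgebra of $\tilde\M$ generated by these fields. It is injective because the vacuum separates $\tilde\M$. So $A$ is the restriction of some $\tilde A\in\tilde\M$ with $\|\tilde A\|=\|A\|$.

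The $(j,n-j)$ component of $V\tilde A\tilde\Omega$ is $\sqrt\beta\,(A\Omega)_n$, where $\beta=\binom njq^j(1-q)^{n-j}$. This is the largest term of a binomial distribution, so $\beta\ge1/(n+1)$. Define
\[
\langle\Psi',B_\xi\Psi\rangle=\beta^{-1/2}\langle\Psi'\otimes\xi,\,V\tilde AV^*(\Psi\otimes\Omega)\rangle .
\]
Since $V\tilde AV^*$ commutes with $\M'\otimes1$, we have $B_\xi\in\M$. Both assertions follow.
\end{proof}

Let $E(\te)=\sum_j\cosh\te_j$.

\begin{definition}
For $\delta>0$, $\Tu_n(\delta)$ is the space of analytic solutions of \eqref{sym} on the tube $\{|\im\zeta_j|<2\la\}$ for which
\[
\tn\psi:=\sup\big\{\|e^{\delta E}\psi_y\|_2\,:\,2\la>y_1\ge\dots\ge y_n>-2\la\big\}<\infty .
\]
\end{definition}

By \eqref{sym}, the same bound holds for the other orderings of $y$, up to a factor depending on $n$. Cauchy's formula then shows that point evaluations are continuous, and that $\|\psi(\te-iy)\|=O(e^{-\delta'E(\te)})$ on smaller tubes for each $\delta'<\delta$. This justifies the contour shifts below.

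\begin{proposition}\label{prop:hardy}
Let $S$ be regular, $s>0$, $n\ge1$ and $Z\ge1$. Suppose that $\|\Xi_j(s)\|_1\le Z$ for $0<j<n$. Then $\Xi_n(s)$ maps $\M$ into $\Tu_n(ms/4)$, and
\[
\tn{\Xi_n(s)A}\le((n+1)Z)^{1/4}\|A\| .
\]
\end{proposition}
\begin{proof}
Let $\|A\|=1$ and $0<j<n$. Take finitely many orthonormal $\xi_i\in\Hil_{n-j}$, and put
\[
F(z)=\bigoplus_ie^{-zsH}\Delta^{z/4}(B_{\xi_i}\Omega)_j,\qquad 0\le{\rm Re}\,z\le1 .
\]
This function is bounded and continuous, and analytic in the interior. On ${\rm Re}\,z=0$ we have $\|F\|\le\|(A\Omega)_n\|\le1$. For $z=1+i\tau$, its components are, up to a unitary, the images under $\Xi_j(s)$ of $\Delta^{i\tau/4}B_{\xi_i}\Delta^{-i\tau/4}\in\M$. Lemmas~\ref{lem:slice} and \ref{lem:nuc}~$i)$ give $\|F\|\le\sqrt{n+1}\,Z$ on that line. By the three lines theorem, $\|F(\frac12)\|\le((n+1)Z)^{1/2}$.

Let $s'=s/\sqrt2$ and $\varphi=(U_{s'}A\Omega)_n$. We apply \eqref{shift} with $y=\pi/4$ and let the $\xi_i$ exhaust a basis. This gives
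\[
\|\varphi_{v_j}\|_2\le((n+1)Z)^{1/2},\qquad v_j=(\underbrace{\tfrac\pi4,\dots,\tfrac\pi4}_{j},0,\dots,0).
\]
By modular theory, $\|\varphi_{(y,\dots,y)}\|_2\le1$ for $0\le y\le\pi$, which also covers $j=0,n$. The midpoints between the $v_j$ and $\frac{7\pi}8(1,\dots,1)$ are the vertices of the simplex $\frac{9\pi}{16}\ge y_1\ge\dots\ge y_n\ge\frac{7\pi}{16}$. By convexity, $\chi=\Delta^{1/4}\varphi$ satisfies
\[
\|\chi_y\|_2\le((n+1)Z)^{1/4}\qquad\text{for }\tfrac\pi{16}\ge y_1\ge\dots\ge y_n\ge-\tfrac\pi{16}.
\]

Any $y$ with $|y_j|\le2\la$ can be ordered by a permutation. The $S$-factors relating the two orderings in \eqref{sym} are bounded and analytic because $4\la\le\kappa$. So $\chi_y\in L^2$ for all these $y$, and $\chi$ is analytic on the tube by the Paley--Wiener theorem. Finally, $\Xi_n(s)A=e^{-(s-s')H}\chi$. On the tube, the first factor has norm at most $e^{-msE/4}$, since $(1-2^{-1/2})\cos\frac\pi{16}>\frac14$.
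\end{proof}

\section{Counting wedge-local wavefunctions}

In this section $S$ is regular and $\delta=ms/4$. The definition of $\ell$ gives
\begin{equation}\label{range}
\delta\cosh(\ell+\log X)\ge X,\qquad X\ge1 .
\end{equation}

\subsection{A Coulomb gas bound on the particle number}\label{sec:coulomb}

The Green function and the Poisson kernel of the strip $|\im z|<\la$ at the origin are
\[
g(x)=-\log\Big|\tanh\frac{\pi x}{4\la}\Big|,\qquad \mathcal P(x)=\frac1{4\la\cosh(\pi x/2\la)},\qquad\int\mathcal P=\frac12 .
\]
Put $V_{ab}=\delta_{ab}\,g-\mathcal P*u_{ab}$.

\begin{lemma}\label{lem:jensen}
If the block decomposition is exclusive, every $\psi\in\Tu_n(\delta)$ satisfies
\[
\sum_\ba\int\|\psi^\ba(\te)\|^2\exp\Big(\frac12\sum_{i\ne j}V_{a_ia_j}(\te_j-\te_i)\Big)d^n\te\le\tn\psi^2 .
\]
\end{lemma}
\begin{proof}
Fix $\ba$, a point $\te$ with pairwise distinct differences, and $I\subset\{1,\dots,n\}$. Let $h^-_I(z)=\psi(\te_I+z,\te_{I^c})$ and $h^+_I(z)=\psi(\te_{I^c},\te_I+z)$, where each variable keeps its block label. By \eqref{pauli}, $h_I^-$ vanishes at $z=\te_j-\te_i$ whenever $i\in I$, $j\notin I$ and $a_i=a_j$. By \eqref{sym},
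\[
\|h_I^-(x+i\la)\|\le\|h_I^+(x+i\la)\|\exp\sum_{i\in I,\,j\notin I}u_{a_ia_j}(\te_j-\te_i-x).
\]
Divide $h_I^-$ by the factor $\tanh\frac{\pi(z-z_0)}{4\la}$ for each of these zeros $z_0$. These factors have modulus one on $\im z=\pm\la$. Subharmonicity of the logarithm of the norm then gives
\[
\log\|\psi^\ba(\te)\|+\sum_{i\in I,\,j\notin I}V_{a_ia_j}(\te_j-\te_i)\le\int\mathcal P(x)\sum_\pm\log\|h^\pm_I(x\pm i\la)\|\,dx .
\]
We average over all $2^n$ subsets $I$. Each ordered pair $(i,j)$ appears on the left with frequency $1/4$. Now multiply by two and use convexity of the exponential. The integrand in the lemma is then bounded by the average of $\int\mathcal P(x)\sum_\pm\|h_I^\pm(x\pm i\la)\|^2dx$. In both terms the imaginary parts are ordered as in the definition of $\tn\psi$. Integrating over $\te$ and summing over $\ba$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:number}
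Let $S$ have order $\alpha$, and let $0<\eps\le1$. There is $C_\eps$ such that for all $t\ge1$ and $\psi\in\Tu_n(\delta)$,
\[
\|\psi\|_2\le e^{-t-n}\tn\psi\qquad\text{if }n\ge\eps t+C_\eps\LL_\alpha .
\]
\end{proposition}
\begin{proof}
Let $L=\ell+\log(t+n+1)$. By \eqref{range}, the part of $\psi$ outside $[-L,L]^n$ has norm at most $e^{-t-n-1}\tn\psi$.

Inside the cube we replace $g$ by the smaller function $g(\cdot+i\sigma)$, where $\sigma=\sigma_0L^{-\alpha}$ and $\sigma_0$ is a small constant. The resulting kernel $V^\sigma\le V$ has the Fourier transform
\[
\hat V^\sigma(k)=\frac{\pi\la}{\cosh\la k}\Big[\frac{\sinh(\la-\sigma)k}{\la k}-\hat w(k)\Big].
\]
For $|k|\ge1$ the bracket is non-negative, because $\|w\|\le1\le\la^{-1}\sinh(\la-\sigma)$. For $|k|\le1$ it is at least $c|k|^\alpha-C\sigma$, by \eqref{order}. So for small $\sigma_0$, the matrix $\hat V^\sigma(k)$ is at least $cL^{-\alpha}$ on $\frac1{2L}\le|k|\le1$, and at least $-C\sigma_0L^{-\alpha}$ on $|k|\le\frac1{2L}$.

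The vector $\rho_a(k)=\sum_{j:a_j=a}e^{ik\te_j}$ has $|\rho(k)|^2\le n^2$ for all $k$, and $|\rho(k)|^2\ge n^2/4d$ for $|k|\le1/L$. Decreasing $\sigma_0$ if necessary, we get
\[
\sum_{i,j}V^\sigma_{a_ia_j}(\te_j-\te_i)=\frac1{2\pi}\int(\rho(k),\hat V^\sigma(k)\rho(k))\,dk\ge cn^2L^{-1-\alpha}.
\]
Each term with $i=j$ is at most $g(i\sigma)\le C(1+\alpha\log L)$. By Lemma~\ref{lem:jensen}, the part of $\psi$ inside the cube has norm at most
\[
\exp\big(-cn^2L^{-1-\alpha}+Cn(1+\alpha\log L)\big)\tn\psi .
\]
As $t\le n/\eps$, this is below $e^{-t-n-1}\tn\psi$ once $n\ge C'_\eps L^{1+\alpha}(1+\alpha\log L)$. Here $L\le\ell+\log n+\log(3/\eps)$. Distinguishing $\log n\le\ell$ and $\log n>\ell$, we see that the condition holds for $n\ge C_\eps\LL_\alpha$.
\end{proof}

\subsection{Sampling at Bethe roots}\label{sec:sampling}

Fix $W\ge1$ such that $\gamma:=e^{-\la W/3}\le1/16$. For block labels $\ba$ and {\em levels} $r\in\Nl_0^n$, consider the equations
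\begin{equation}\label{bethe}
\Theta_j(\te):=(r_j+1)W\te_j+\sum_{i\ne j}\eta_{a_ia_j}(\te_j-\te_i)=2\pi\nu_j,\qquad\nu\in\Zl^n .
\end{equation}
By Lemma~\ref{lem:phase}, the Jacobian $\Theta'$ is bounded, and it is the sum of ${\rm diag}((r_j+1)W)$ and a graph Laplacian with non-negative weights. So $\Theta$ is the gradient of a uniformly convex function, and \eqref{bethe} has exactly one solution for each $\nu$.

Given $R\in\Nl$ and $X\ge1$, we call $(\ba,\te)$ a {\em node} if $\delta E(\te)\le X$ and $\te$ solves \eqref{bethe} for some $\nu$ and some $r$ with $|r|:=\sum_jr_j\le R$.

\begin{proposition}\label{prop:sampling}
If $\psi\in\Tu_n(\delta)$ satisfies $\psi^\ba(\te)=0$ at all nodes, then
\begin{equation}\label{sampling}
\|\psi\|_2^2\le\big(e^{7n\sqrt\gamma}\,\gamma^{R/2}+4^{n+R}e^{-X}\big)\tn\psi^2 .
\end{equation}
\end{proposition}
\begin{proof}
The function $G^\ba(\zeta)=(\psi^\ba(\bar\zeta),\psi^\ba(\zeta))$ is analytic and symmetric in the pairs $(a_j,\zeta_j)$. For $\mu\in\Zl^n$ put
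\[
\Phi^\ba_\mu(\zeta)=\exp\Big(i\sum_{i<j}(\mu_j-\mu_i)\,\eta_{a_ia_j}(\zeta_j-\zeta_i)\Big),
\]
so that $e^{i\mu\cdot\Theta}=\Phi^\ba_\mu\prod_je^{i\mu_j(r_j+1)W\te_j}$. We claim that for all $k\in\Nl^n$,
\begin{equation}\label{fourier}
\sum_\ba\Big|\int G^\ba\,\Phi^\ba_\mu\prod_je^{i\mu_jk_jW\te_j}\,d^n\te\Big|\le\tn\psi^2\prod_j\gamma^{k_j|\mu_j|}.
\end{equation}
By symmetry we may assume $\mu_1\le\dots\le\mu_n$. Shift the contour to $\im\zeta_j=\frac\la3\,{\rm sign}\,\mu_j$. The exponentials then give the product on the right, and the arguments of $\psi(\zeta)$ are ordered as in $\tn\psi$.

The arguments of $\psi(\bar\zeta)$ have to be reversed by means of \eqref{sym}. By \eqref{major}, this costs at most $\exp\im\eta_{a_ia_j}(\zeta_j-\zeta_i)$ for each pair $i<j$ with $\im\zeta_i<\im\zeta_j$, and nothing for the other pairs. For each pair of the first kind we have $\mu_j-\mu_i\ge1$, so $\Phi_\mu^\ba$ compensates the cost. The Cauchy--Schwarz inequality in $\te$ and $\ba$ now gives \eqref{fourier}.

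Next we apply Poisson summation to $(G^\ba/\det\Theta')\circ\Theta^{-1}$. This function is continuous and rapidly decreasing, and its Fourier coefficients are summable by \eqref{fourier}. Hence
\begin{equation}\label{poisson}
Q_r(\psi):=\sum_\ba\sum_{\Theta(\te)\in2\pi\Zl^n}\frac{(2\pi)^n\|\psi^\ba(\te)\|^2}{\det\Theta'(\te)}
=\sum_\ba\sum_{\mu\in\Zl^n}\int G^\ba e^{i\mu\cdot\Theta}\,d^n\te .
\end{equation}
The term $\mu=0$ equals $\|\psi\|_2^2$. So $Q_r(\psi)\le2^n\tn\psi^2$, and $Q_r(\psi)\to\|\psi\|_2^2$ as $\min_jr_j\to\infty$.

Put $Q_r=0$ if some $r_j=-1$, and form the mixed differences $\mathcal D_r=\sum_{\epsilon\in\{0,1\}^n}(-1)^{|\epsilon|}Q_{r-\epsilon}$. In the Fourier series of $\mathcal D_r$, a variable with $r_j>0$ carries the factor $e^{i\mu_j(r_j+1)W\te_j}-e^{i\mu_jr_jW\te_j}$, which vanishes for $\mu_j=0$. Therefore \eqref{fourier} gives
\[
|\mathcal D_r|\le\tn\psi^2\prod_{r_j=0}\frac{1+\gamma}{1-\gamma}\prod_{r_j>0}\frac{4\gamma^{r_j}}{1-\gamma}.
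\]
By telescoping, $\|\psi\|_2^2=\sum_r\mathcal D_r$. Inserting $1\le\gamma^{(R-|r|)/2}$, we bound the terms with $|r|>R$ by
\[
\gamma^{R/2}\Big(\frac{1+\gamma}{1-\gamma}+\frac{4\sqrt\gamma}{(1-\gamma)(1-\sqrt\gamma)}\Big)^n\tn\psi^2\le\gamma^{R/2}e^{7n\sqrt\gamma}\tn\psi^2 .
\]

There are at most $2^{n+R}$ terms with $|r|\le R$, and each is a signed sum of at most $2^R$ numbers $Q_{r'}(\psi)$ with $|r'|\le R$. By assumption, only points with $\delta E>X$ contribute to these. The function $e^{\delta E/2}\psi$ lies in $\Tu_n(\delta/2)$, with norm at most $\tn\psi$. Thus $Q_{r'}(\psi)\le e^{-X}Q_{r'}(e^{\delta E/2}\psi)\le2^ne^{-X}\tn\psi^2$, which completes the proof.
\end{proof}

Nodes that differ by a permutation impose the same condition on $\psi$. In the exclusive case, nodes of the form \eqref{pauli} impose none. Let $\NN$ be the number of the remaining permutation classes.

\begin{lemma}\label{lem:count}
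Let $L=\ell+\log X$.
\begin{enumerate}
\item For every regular $S$, $\log\NN\le C(X/\delta+n+R+W)$.
\item If $w$ is finite, $\log\NN\le C(n+R+WL)$.
\item If the decomposition is exclusive and $\|w\|\le1$, then $\log\NN\le C(R+WL)\log(n+R+WL)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A class is determined by the multiset of triples $\tau_j=(a_j,r_j,\nu_j)$. For a weight $f\ge0$, the number of $n$-element multisets with $\sum_jf(\tau_j)\le Y$ is at most
\begin{equation}\label{gen}
2^ne^Y\prod_\tau\big(1-\tfrac12e^{-f(\tau)}\big)^{-1}\le2^n\exp\Big(Y+\sum_\tau e^{-f(\tau)}\Big).
\end{equation}

$i)$ Put $N_r=(r+1)W+n+X/\delta$. Since $|\eta_{ab}(\te)|\le C|\te|$ and $\sum_j|\te_j|\le X/\delta$, we have $|\nu_j|\le CN_{r_j}(1+|\te_j|)$. Apply \eqref{gen} with $f=r+|\nu|/N_r$ and $Y=R+C(n+X/\delta)$.

$ii)$ By \eqref{range}, $|\te_j|\le L$ at each node. The $\eta_{ab}$ are now bounded on $\Rl$, so $|\nu_j|\le C((r_j+1)WL+n)$. Apply \eqref{gen} to these triples, with $f=r$ and $Y=R$.

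$iii)$ If $\tau_i=\tau_j$, uniqueness in \eqref{bethe} gives $\te_i=\te_j$. So we may assume that all triples are distinct. Fix the numbers $n_a$ of particles in each block, for which there are at most $(n+1)^d$ choices.

The range of $\eta_{ba}$ is an interval of length $2\pi w_{ab}$ containing $0$. Hence the $\nu_j$ of level zero in block $a$ lie in a fixed set of at most $WL+1+\sum_bw_{ab}n_b$ integers. At least $n_a-R$ of these are occupied. The number $h_a\ge0$ of unoccupied ones therefore satisfies
\[
h_a\le WL+1+R+\sum_bw_{ab}n_b-n_a .
\]
The Perron--Frobenius theorem, applied to the irreducible components of $w$, gives a vector $v$ with positive entries and $wv\le v$. Multiplying by $v_a$ and summing, we find $\sum_ah_a\le C(R+WL)$.

A class is specified by the unoccupied integers and by at most $R$ triples of positive level. Each of these is chosen from at most $(n+R+WL)^C$ possibilities.
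\end{proof}

\section{The Area Law and Examples}\label{sec:main}

\begin{theorem}\label{thm:upper}
Let $S$ be a regular S-matrix and $0<p\le1$.
\begin{enumerate}
\item There is $s_p<\infty$ such that $\|\Xi(s)\|_p<\infty$ for all $s>s_p$.
\item If $S$ has order $\alpha$, then $\log\|\Xi(s)\|_p\le C\LL_\alpha$ for all $s>0$.
\item If $S$ has an exclusive decomposition into one-dimensional blocks with $\|w\|\le1$, then $\log\|\Xi(s)\|_p\le C\ell\log^2\ell$ for all $s>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Xi^N=\sum_{n\le N}\Xi_n(s)$ for $N\le\infty$. Suppose that $Z\ge1$ bounds $\|\Xi_j(s)\|_1$ for all $0<j<N$. We will show that
\begin{equation}\label{boot}
\|\Xi^N\|_p\le Ce^{2D/p}Z^{1/4},
\end{equation}
where $D=C$, $C\LL_\alpha$ and $C\ell\log^2\ell$ in the three cases, independently of $N$ and $Z$. This suffices. Indeed, $\|\Xi_j(s)\|_1\le\|\Xi^j\|_p$, so induction on $N$ gives $\|\Xi^N\|_p\le Z_*:=(Ce^{2D/p})^{4/3}$ for all finite $N$. Then \eqref{boot} applies to $N=\infty$ with $Z=Z_*$.

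Let $t\ge1$, $\|A\|\le1$ and $\psi_n=\Xi_n(s)A$. By Prop.~\ref{prop:hardy}, $\tn{\psi_n}\le((n+1)Z)^{1/4}$ for $1\le n\le N$. In each case we will choose $W$, and an integer $n_*$ such that $\|\psi_n\|_2\le e^{-t-n}\tn{\psi_n}$ for $n>n_*$. We then put
\[
t'=2t+2\log(n_*+1),\qquad R=\Big\lceil\frac{6(t'+7n_*\sqrt\gamma)}{\la W}\Big\rceil,\qquad X=t'+2n_*+2R .
\]
For $n\le n_*$, the bracket in \eqref{sampling} is at most $2e^{-t'}$.

Let $\X_t\subset\M$ be the subspace on which $\psi_0=0$ and each $\psi_n$, $1\le n\le\min\{n_*,N\}$, vanishes at all nodes. Summing over $n$, we get $\|\Xi^N|_{\X_t}\|\le CZ^{1/4}e^{-t}$. With $d_*=\max_a\dim\K_a$, the logarithm of the codimension of $\X_t$ is at most
\[
K_t=\log(n_*+1)+n_*\log d_*+\max_{n\le n_*}\log^+\NN .
\]
By Lemma~\ref{lem:nuc}~$ii)$, it remains to arrange $K_t\le D+pt/8$.

$i)$ Use a single block, and let $\delta\ge2$. Since $E\ge n$, we have $\|\psi_n\|_2\le e^{-\delta n}\tn{\psi_n}$, so we may take $n_*=\lceil2t/\delta\rceil$. Then $R\le Ct/W+1$ and $X\le Ct$. Lemma~\ref{lem:count}~$i)$ gives $K_t\le C(t/\delta+t/W+W)$. We fix $W$ large, and obtain the required bound for all sufficiently large $\delta=ms/4$.

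$ii)$ For small $\eps$, take $n_*=\lceil\eps t+C_\eps\LL_\alpha\rceil$ from Prop.~\ref{prop:number}, and $W=1/\eps$. Then $R\le C\eps(t+n_*)+1$ and $X\le C(t+n_*)$. Hence $WL\le\eps(t+n_*)+C_\eps\ell$. Lemma~\ref{lem:count}~$ii)$ gives $K_t\le C\eps t+C'_\eps\LL_\alpha$, and we fix $\eps$ with $C\eps\le p/8$.

$iii)$ Here $d_*=1$ and $S$ has order $2$. Take $n_*=\lceil t+C\LL_2\rceil$ from Prop.~\ref{prop:number}, so that $n_*\le CT^4$ with $T=t+\ell$. Let $W=M\log T$, with a constant $M$ so large that $n_*\sqrt\gamma\le1$. Then
\[
R\le\frac{Ct}{M\log T}+C,\qquad L\le\ell+C\log T,\qquad\log(n_*+R+WL)\le C\log M\,\log T .
\]
Lemma~\ref{lem:count}~$iii)$ gives
\[
K_t\le C\,\frac{\log M}M\,t+C_M(\ell+\log T)\log^2T .
\]
Fix $M$ so that the first term is at most $pt/16$. If $t\le\ell^2$, the second term is $O(\ell\log^2\ell)$. Otherwise it is $O(\sqrt t\log^2t)$, and hence at most $pt/16+C$.
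\end{proof}

The next theorem needs no regularity. Its proof places independent excitations at about $\ell$ different scales, as is done for entanglement in conformal theories in \cite{HS}.

\begin{theorem}\label{thm:lower}
For every S-matrix there is $c>0$ such that $\|\Xi(s)\|_1\ge c\,(ms)^{-c}$ for all $s>0$.
\end{theorem}
\begin{proof}
Fix a real test function $f$ with compact support in the right wedge and $f^+\ne0$. Put $g=\Delta^{1/4}f^+$. Both $f^+$ and $g$ decay faster than any exponential in $\te$. Let $v$ be the normalized restriction of $g$ to a bounded interval on which it is not zero, and let $g_0=\langle v,g\rangle>0$. We write $|\cdot|$ for the pointwise norm.

Denote by $f^{(j)},g^{(j)},v^{(j)}$ the images under the boost by rapidity $j\te_0$. Choose $\te_0$ so large that the $v^{(j)}$ have disjoint supports and
\begin{equation}\label{overlap}
\langle|v|,|g^{(j)}|\rangle\le g_0\,100^{-|j|},\qquad j\in\Zl .
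\end{equation}
Let $\mathcal J$ be the set of $j\ge0$ such that $sH\le1$ on the support of $v^{(j)}$. It has at least $\te_0^{-1}\log(1/ms)-C$ elements. For $\Lambda=\{j_1<\dots<j_n\}\subset\mathcal J$ put
\[
Y=\phi'(f^{(j_n)})\cdots\phi'(f^{(j_1)}),\qquad\Psi_\Lambda=e^{sH}\sqrt{n!}\,P_n\big(v^{(j_1)}\otimes\dots\otimes v^{(j_n)}\big).
\]
The $\Psi_\Lambda$ are mutually orthogonal, with $\|\Psi_\Lambda\|\le e^n$. Moreover $\langle\Psi_\Lambda,e^{-sH}\Delta^{1/4}Y\Omega\rangle=g_0^na_n$, where $a_0=1$ and
\[
a_k=g_0^{-k}\sum_{\pi\in\mathfrak S_k}\big\langle v^{(j_1)}\otimes\dots\otimes v^{(j_k)},\,D_k(\pi)\,g^{(j_1)}\otimes\dots\otimes g^{(j_k)}\big\rangle .
\]

Each $\pi$ splits uniquely into a permutation of the first $k-r$ letters and a permutation of the last $r$ letters that does not split further. This gives $a_k=\sum_{r=1}^ka_{k-r}\beta_{k,r}$ with $\beta_{k,1}=1$. A permutation of $r$ letters that does not split has $\sum_i|\pi(i)-i|\ge2(r-1)$. By unitarity of $S$ and \eqref{overlap},
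\[
|\beta_{k,r}|\le100^{1-r}\Big(\sum_{j\in\Zl}10^{-|j|}\Big)^r\le50^{1-r},\qquad r\ge2 .
\]
Induction gives $|a_k|\ge\frac12|a_{k-1}|$, so $|a_n|\ge2^{-n}$.

We now replace $Y$ by a bounded operator. For a finite particle vector $\Psi$, the pointwise norm $|\Psi|$ is a symmetric function. By unitarity of $S$, $|\phi'(f^{(j)})\Psi|$ is dominated by the free Bose field with wavefunction $h_j=|f^{(j)+}|$, applied to $|\Psi|$. So $\|Y^*Y\Omega\|^2$ and $\|YY^*\Omega\|^2$ are bounded by Gaussian moments of order $4n$, in which each $h_{j_i}$ occurs four times. By Wick's theorem these are at most $(4\sum_{j\in\Zl}\langle h_0,h_j\rangle)^{2n}=:C_0^{2n}$.

The product of the self-adjoint fields, on its natural domain, commutes with the unitaries in $\M'$ and has a densely defined adjoint. Its closure $Y$ is therefore affiliated with $\M$. Let $A=Y\,1_{[0,\varrho]}((Y^*Y)^{1/2})\in\M$. Then $\|A\|\le\varrho$, and
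\[
\|\Delta^{1/4}(Y-A)\Omega\|^2\le\|(Y-A)\Omega\|\,\|(Y-A)^*\Omega\|\le C_0^{2n}/\varrho^2 .
\]
With $\varrho=2(2eC_0/g_0)^n$ we get $|\langle\Psi_\Lambda,\Xi(s)A\rangle|\ge\frac12(g_0/2)^n$. Hence $\|\Xi(s)^*\Psi_\Lambda\|\ge c^n\|\Psi_\Lambda\|$, which also holds for $n=0$. By Lemma~\ref{lem:nuc}~$i)$,
\[
\|\Xi(s)\|_1^2\ge\sum_{\Lambda\subset\mathcal J}c^{2|\Lambda|}=(1+c^2)^{|\mathcal J|}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor}
Let $S$ be regular, with an exclusive block decomposition for which $\|w\|<1$. Then for each $0<p\le1$,
\[
c\,(ms)^{-c}\le\|\Xi(s)\|_1\le\|\Xi(s)\|_p\le C\,(ms)^{-C},\qquad0<ms\le1 .
\]
\end{corollary}

\noindent{\em Remark.} In the cases $ii)$ and $iii)$ of Thm.~\ref{thm:upper}, the vacuum is cyclic for every double cone algebra, by \cite[Thm.~3.4]{AL}. By \cite[Thms.~3, 4]{HS}, the relative entanglement entropy of the vacuum between two wedges at distance $s$ is at most $\log\|\Xi(s)\|_1$. It therefore obeys the same upper bounds.

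\bigskip

We turn to examples. Three elementary facts serve to compute $w$, always for small $\la$. First, suppose that $S(\te)$ has the eigenvalue $\sigma(\te)$ on a fixed vector $e\otimes e'$, up to a flip. By unitarity and \eqref{crossing}, $|\sigma|\le1$ on both boundary lines of the physical strip, and hence inside. Thus $|\sigma(\te-i\la)|\ge1$. Second, if a phase factor $\sigma$ is analytic near $\Rl$ and converges exponentially at $\pm\infty$, Cauchy's theorem shows that $\int\log|\sigma(\te-i\la)|d\te$ is $\la$ times the total increase of $\arg\sigma$. Third, if
\begin{equation}\label{intrep}
\sigma(\te)=-\exp\Big(2i\int_0^\infty h(k)\,\frac{\sin k\te}{k}\,dk\Big)
\end{equation}
with $h$ exponentially decreasing, then $\log|\sigma(\te-i\la)|$ has the Fourier transform $2\pi h(|k|)\sinh(\la k)/k$.

\medskip

{\em The sine-Gordon model} \cite{ZZ}. In the repulsive regime $\xi=\beta^2/(8\pi-\beta^2)>1$, the S-matrix on $\K=\Cl^2$ is regular. It has fixed orthogonal eigenspaces, with eigenvalues
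\[
\sigma(\te)\ \ (\text{on }e_\pm\otimes e_\pm),\qquad
\sigma(\te)\,\frac{\sinh\frac{i\pi+\te}{2\xi}}{\sinh\frac{i\pi-\te}{2\xi}},\qquad
\sigma(\te)\,\frac{\cosh\frac{i\pi+\te}{2\xi}}{\cosh\frac{i\pi-\te}{2\xi}} .
\]
Here $\sigma$ is \eqref{intrep} with $2h(k)=\sinh\frac{\pi(\xi-1)k}2\big/\big(\sinh\frac{\pi\xi k}2\cosh\frac{\pi k}2\big)$. We have $S(0)=-1$ and use a single block. On $\im\zeta=-\la$, the first quotient has modulus at most one and the second at least one. The argument of the second increases by $2\pi/\xi$ along $\Rl$. Hence
\[
w=h(0)+\frac1\xi=\frac{\xi+1}{2\xi}<1 ,
\]
and Corollary~\ref{cor} applies at every repulsive coupling.

\medskip

{\em Diagonal S-matrices.} Let $S(\te)\,e_b\otimes e_a=\omega_{ab}(\te)\,e_a\otimes e_b$ with $\omega_{aa}(0)=-1$, and take $\K_a=\Cl e_a$. The sinh-Gordon function $(\sinh\te-i\sin\pi b)/(\sinh\te+i\sin\pi b)$, $0<b<1$, has $w=1$. By Thms.~\ref{thm:upper}~$iii)$ and \ref{thm:lower},
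\[
c\ell-C\le\log\|\Xi(s)\|_p\le C\ell\log^2\ell .
\]
Given a finite graph, put $\omega_{aa}=-1$, $\omega_{ab}=-\omega_{ba}=\tanh(\frac\te2-\frac{i\pi}4)$ for adjacent $a<b$, and $\omega_{ab}=1$ otherwise. Then $2w$ is the adjacency matrix. Corollary~\ref{cor} applies to the Dynkin diagrams of type ADE, and Thm.~\ref{thm:upper}~$iii)$ to their affine extensions.

\medskip

{\em The $O(N)$ $\sigma$-models}, $N\ge3$ \cite{ZZ,LS}. The S-matrix is regular, with $S(0)=-1$.\footnote{In \cite[Sect.~5]{AL}, the coefficients of the identity and the flip are displayed in the opposite order. We use the assignment required by \eqref{crossing} and the braid form of the Yang--Baxter equation.} Put $\vartheta=2\pi/(N-2)$. The eigenvalues on symmetric traceless, antisymmetric and invariant tensors are
\[
\sigma(\te),\qquad-\sigma(\te)\,\frac{\te+i\vartheta}{\te-i\vartheta},\qquad\sigma(\te)\,\frac{(\te+i\vartheta)(\te+i\pi)}{(\te-i\vartheta)(\te-i\pi)} ,
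\]
where $\sigma$ is \eqref{intrep} with $h(k)=(e^{-\pi k}+e^{-\vartheta k})/(1+e^{-\pi k})$. Below the real line the first eigenvalue has the largest modulus, and it is attained on $e\otimes e$ for a null vector $e$. With a single block we obtain $\hat w(k)=h(|k|)\sinh(\la k)/\la k$. Thus $w=1$, and
\[
1-h(k)=\frac{1-e^{-\vartheta k}}{1+e^{-\pi k}}\ge ck,\qquad 0\le k\le1 .
\]
So $S$ has order $1$, and $\log\|\Xi(s)\|_p\le C\ell^2\log\ell$ for all $s>0$.

\medskip

We expect the power law of Corollary~\ref{cor} to hold for the sinh-Gordon and $O(N)$ models as well, but this is not proved here. For the sinh-Gordon model, the extra factor comes from the choice $W\sim\log T$ and from the logarithm in Lemma~\ref{lem:count}~$iii)$. For the $O(N)$ models there is the further loss of imposing $N^n$ conditions at each node. Avoiding it would require control of the internal state as well as of the rapidities.

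\end{document}
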